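\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,hyperref}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\gp}{{\mathfrak p}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\adj}{adj}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\title[Tor algebras in codimension 3]{Tor Algebras of Codimension 3 Varieties have Cube Zero and are Otherwise Arbitrary}
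\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the Tor algebras of projective varieties of codimension 3 in characteristic 0, up to summands on which the multiplication is zero. Apart from the exterior algebra of a complete intersection, they are exactly the finite-dimensional graded-commutative algebras whose augmentation ideal has cube zero. Those generated in degrees $\leq 2$ come from smooth surfaces in $\PP^5$. It follows that the homogeneous coordinate ring of such a surface can have a transcendental Poincar\'e series.
\end{abstract}
\maketitle

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic 0. The \emph{Tor algebra} of a projective variety with homogeneous coordinate ring $R=S/I$ is $\Tor^S(R,k)$, graded by homological degree. Given a graded algebra $B=k\oplus B_+$ and a positively graded vector space $W$, write $B\ltimes W$ for the algebra $B\oplus W$ in which $W\cdot(B_+\oplus W)=0$. Our main result is a realization theorem.

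\begin{theorem}\label{main}
Let $B=k\oplus B_1\oplus B_2\oplus\cdots$ be a finite-dimensional graded-commutative algebra with $B_+^3=0$, generated in degrees $\leq g$, where $g\geq 2$. There is a nondegenerate variety $X\subset\PP^{2g+1}$ of codimension 3 whose Tor algebra is $B\ltimes W$ for some $W$, and whose homogeneous coordinate ring has a formal Koszul complex. If $g=2$, then $X$ can be taken to be a smooth surface in $\PP^5$.
\end{theorem}

The condition on the cube is necessary, because of a vanishing theorem that holds in every codimension:

\begin{theorem}\label{nilpotent}
If $A$ is the Tor algebra of a projective variety of codimension $c$ that is not a complete intersection, then $A_+^c=0$.
\end{theorem}

\begin{corollary}\label{classification}
Let $B=k\oplus B_+$ be a finite-dimensional graded-commutative algebra. Some $B\ltimes W$ is the Tor algebra of a variety of codimension 3 if and only if either $B_+^3=0$ or $B$ is an exterior algebra on three elements of degree 1.\qed
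\end{corollary}

Formality allows us to compute the Betti numbers of the residue field. This gives a negative answer to the Kaplansky--Serre rationality problem in codimension 3, even for smooth varieties:

\begin{corollary}\label{transcendental}
There is a smooth irreducible surface in $\PP^5$ whose homogeneous coordinate ring $R$ has transcendental Poincar\'e series $P^R_k(t)=\sum_i\dim_k\Tor_i^R(k,k)\,t^i$.
\end{corollary}

Eisenbud \cite{Eis} proved that the coordinate ring of a curve in $\PP^3$ is a complete intersection or Golod, and conjectured the same for every unmixed ideal of codimension 2; for monomial ideals see \cite{BCD}. He also drew attention to the problem of how codimension, as opposed to projective dimension, constrains a Tor algebra. Theorem~\ref{nilpotent} gives such a constraint. For $c=2$ it is the vanishing of products that his conjecture predicts for varieties. Theorem~\ref{main} shows that for $c=3$ there is no other constraint, as long as $W$ is ignored.

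The conjecture says that, in codimension 2, unmixed ideals behave like perfect ones. In codimension 3 we find the opposite. When $\pd_SR\leq 3$, the possible multiplications form a short list and the Poincar\'e series is rational, by Weyman \cite{Wey} and Avramov, Kustin and Miller \cite{AKM}. Without the bound on projective dimension, every symmetric bilinear map occurs in the multiplication $\Tor_2\otimes\Tor_2\to\Tor_4$ of a smooth surface. For comparison with Corollary~\ref{transcendental}, Anick's Artinian ring with transcendental Poincar\'e series has codimension 5 \cite{Ani}, and the domain found by Fr\"oberg and Roos \cite{FR}, following Roos and Sturmfels \cite{RS}, has codimension 6.

We show in Proposition~\ref{P4} that $\PP^5$ cannot be replaced by $\PP^4$ in Theorem~\ref{main}. We do not know whether it can be in Corollary~\ref{transcendental}:

\begin{question}
Does the homogeneous coordinate ring of every curve in $\PP^4$ have a rational Poincar\'e series?
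\end{question}

\noindent\textbf{Outline of the proof of Theorem~\ref{main}:} The variety is cut out on a hypersurface $Q=S/(f)$ by a general functional of high degree on a reflexive $Q$-module $N$ of rank 2. Its coordinate ring is resolved by a Koszul complex $0\to L\to N\to Q$, where $L$ is the determinant of $N$. The product in Tor is then induced by $\wedge^2N\to L$. The difficulty is to prescribe this map on Tor while keeping $\depth L\geq3$, which is what excludes embedded components.

In Section~\ref{sec:G} we encode the multiplication of $B$ in a map $\alpha:\wedge^2V\to G$, where $V$ has rank 4 and $G$ is the third syzygy of a module of finite length. In Section~\ref{sec:N} we cut the ranks of $V$ and $G$ down to 2 and 1. Because $V$ has rank 4, the module $\wedge^2V$ carries a quadratic form, and we take $L$ to be the cokernel of $\alpha\alpha^*+\tau$ with $\tau$ general and skew-symmetric. A Cayley transform turns these data into an orthogonal transformation of $\wedge^2V$. Its lift to an endomorphism of $V$ has cokernel $N$. In Section~\ref{sec:X} we show that all other products, and all higher operations, vanish for reasons of degree.\qed

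\smallskip
\textbf{Convention:} Throughout, $S=k[x_1,\dots,x_d]$ has the standard grading and irrelevant ideal $\gm$, and $\PP=\PP^{d-1}$. Varieties are reduced and irreducible. Modules are graded, and maps preserve degree. We put $T_i(M)=\Tor^S_i(M,k)$ and $M^*=\Hom_S(M,S)$. The grading that $T(M)$ inherits from $M$ is called \emph{internal}, and $[1]$ raises homological degrees by 1. A module and its sheaf on $\PP$ have the same name; $M_x$ is the stalk and $M|_x$ the fiber at $x\in\PP$.

\section{What the Tor algebra controls, and why \texorpdfstring{$\PP^5$}{P5} is needed}

\subsection{Formality and Poincar\'e series}
The Tor algebra $A$ of $R=S/I$ is the homology of the Koszul complex $K^R$ on $x_1,\dots,x_d$. We call $K^R$ \emph{formal} if it is quasi-isomorphic, as a DG algebra, to $A$ with zero differential.

For an augmented DG algebra $K$, let $P^K_k(t)$ be the Hilbert series of $\Tor^K(k,k)$ with respect to total homological degree. It is invariant under quasi-isomorphism. If $I\subset\gm^2$, then $P^R_k(t)=(1+t)^dP^{K^R}_k(t)$; see \cite{AvrHopf} or \cite[Section 7.2]{AvrInf}. The Ext algebra of $B\ltimes W$ is the free product of that of $B$ and a tensor algebra. So, in the situation of Theorem~\ref{main},
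\begin{equation}\label{eq:series}
\frac{(1+t)^d}{P^R_k(t)}=\frac1{P^B_k(t)}-tH_W(t),
\end{equation}
where $H$ denotes a Hilbert series.

\begin{proof}[Proof of Corollary~\ref{transcendental}]
Let $\Lambda$ be a standard graded commutative algebra with $\Lambda_3=0$, and let $\Lambda^!(z)$ be the Hilbert series of its quadratic dual. L\"ofwall's formula \cite{Lof} for $P_\Lambda(x,y)=\sum\dim_k\Tor^\Lambda_i(k,k)_j\,x^iy^j$ is
\[
\frac1{P_\Lambda(x,y)}=\frac{1+x^{-1}}{\Lambda^!(xy)}-\frac{H_\Lambda(-xy)}x .
\]
Let $B$ be $\Lambda$ with its degrees doubled, so that $P^B_k(t)=P_\Lambda(t,t^2)$. Theorem~\ref{main} with $g=2$ and \eqref{eq:series} give a smooth surface in $\PP^5$ with
\[
\frac{(1+t)^6}{P^R_k(t)}=\frac{1+t^{-1}}{\Lambda^!(t^3)}-\frac{H_\Lambda(-t^3)}t-tH_W(t).
\]
Thus $P^R_k$ is transcendental whenever $\Lambda^!$ is. Anick's ring \cite{Ani} is such a $\Lambda$. Another, worked out in \cite[Sections 3 and 4]{LLR}, has $H_\Lambda(z)=1+6z+10z^2$ and
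\[
\Lambda^!(z)=\frac1{(1+z)(1-2z)^2(1-3z+z^2)}\prod_{n\geq2}\frac{(1+z^{2n-1})^2}{(1-z^{2n})^2}.\qedhere
\]
\end{proof}

\subsection{An obstruction in \texorpdfstring{$\PP^4$}{P4}}

\begin{proposition}\label{P4}
If $A$ is the Tor algebra of a variety of positive dimension in $\PP^4$, then $A_2\cdot A_2=0$.
\end{proposition}

\begin{proof}
Here $\pd_SR\leq4$, so $\Tor_4^S(R,R)=\Hom_S(\Ext^4_S(R,S),R)$. This is zero, because $\Ext^4_S(R,S)$ is supported in codimension $\geq 4$ and $I$ is a prime of codimension $\leq3$.

Let $\FF$ be a graded-commutative DG algebra resolution of $R$ over $S$ with $F_0=S$. The rule $z\mapsto\bar z=z\otimes1-1\otimes z$ defines a chain map $\FF/S\to\FF\otimes_S\FF$. Its fourfold product $(\FF/S)^{\otimes4}\to\FF\otimes_S\FF$ goes from a free complex in degrees $\geq4$ to a complex with no homology in those degrees, so it is null-homotopic. Hence $\bar z^4=0$ in $A\otimes_kA$ for every $z\in A_2$. The component of $\bar z^4$ in $A_4\otimes A_4$ is $6z^2\otimes z^2$. Thus $z^2=0$, and polarization finishes the proof.
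\end{proof}

\subsection{Origin of the methods}
Syzygy bundles of modules of finite length have been used to construct varieties with prescribed cohomology since the work of Horrocks \cite{Hor} and Rao \cite{Rao}. Here they are used to prescribe a product. The Cayley transform and the isomorphism $PGL_4\cong PSO_6$ are classical. The proof of Theorem~\ref{nilpotent} is modeled on the proof of Skoda's theorem in \cite[Section 9.6]{Laz}; related complexes on blowups appear in \cite{LL} and \cite{MMRS}. The elements $\bar z$ above are the zero-divisors used by Farber \cite{Far} in topology.

\section{Tools}\label{sec:tools}

Besides Bertini's theorem for globally generated vector bundles and the acyclicity lemma of Peskine and Szpiro \cite{PS}, we need four known results.

\begin{theorem}[Kadeishvili \cite{Kad}]\label{kad}
The homology of a DG algebra over $k$ has a quasi-isomorphic $A_\infty$-structure, with operations $m_r$ of homological degree $r-2$, such that $m_1=0$ and $m_2$ is the induced product. If the algebra has an internal grading, the $m_r$ can be chosen to preserve it.
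\end{theorem}

We apply this to the augmentation ideal of $K^R$. If $m_r=0$ on $A_+$ for all $r\geq3$, then $K^R$ is formal.

\begin{theorem}[Auslander and Bridger \cite{AB}]\label{AB}
If $M$ is a finitely generated $S$-module with $\depth M_\gp\geq\min(3,\codim\gp)$ for all primes $\gp$, then $M$ is reflexive and $\Ext^1_S(M^*,S)=0$.
\end{theorem}

\begin{theorem}[Local vanishing {\cite[Theorem 9.4.1]{Laz}}]\label{vanishing}
Let $\pi:Z\to\operatorname{Spec}S$ be a log resolution of an ideal $I$, with $I\cO_Z=\cO_Z(-D)$ and relative canonical divisor $K_\pi$. Then $R^i\pi_*\cO_Z(K_\pi-jD)=0$ for $i>0$ and $j\geq0$.
\end{theorem}

The direct image $\pi_*\cO_Z(K_\pi-jD)$ is the multiplier ideal $\cJ(I^j)$, and $\cJ(I^0)=S$. If $I$ is prime of codimension $c$, then $\cJ(I^c)\subset I$. Indeed, this can be checked at the generic point of $V(I)$, where one blowup is a log resolution and $K_\pi=(c-1)D$.

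\begin{lemma}\label{spin}
Let $V$ be a 4-dimensional vector space over an extension field of $k$. Every element of the special orthogonal group of the pairing $\wedge^2V\times\wedge^2V\to\wedge^4V$ is a scalar multiple of $\wedge^2\sigma$ for some $\sigma\in GL(V)$.
\end{lemma}

This holds because $\wedge^2$ induces the isomorphism of split groups $PGL_4\cong PSO_6$, and every point of $PGL_4$ over a field lifts to $GL_4$.

\section{\texorpdfstring{$\Tor_+^{\otimes c}\to\Tor_+$}{Products of c classes}}\label{sec:nil}

\begin{proof}[Proof of Theorem~\ref{nilpotent}]
Let $\FF$ be the minimal free resolution of $R=S/I$. Choose a chain map $\FF^{\otimes c}\to\FF$ that is the identity of $S$ in degree 0; it induces the $c$-fold product on $A=\FF\otimes k$. With notation as in Theorem~\ref{vanishing}, the complex $\pi^*\FF$ has a subcomplex
\[
\cK:\quad\cdots\longrightarrow\pi^*F_2\longrightarrow\pi^*F_1\longrightarrow\cO_Z(-D)
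\]
of locally free sheaves. We claim that the resulting map $\varphi:\cK^{\otimes c}\to\pi^*\FF$ is zero in the derived category of $Z$.

Since $\pi^!\FF=\pi^*\FF(K_\pi)$, Grothendieck duality reduces the claim to the vanishing of the adjoint map
\[
R\pi_*\big(\cK^{\otimes c}(K_\pi)\big)\longrightarrow R\pi_*\big(\pi^*\FF(K_\pi)\big)=\FF .
\]
Each term of $\cK^{\otimes c}$ is a sum of sheaves $\cO_Z(-jD)$ with $j\geq0$. By Theorem~\ref{vanishing} we may therefore apply $\pi_*$ term by term. We obtain a chain map which in degree 0 is the inclusion $\cJ(I^c)\subset S$. As $\cJ(I^c)\subset I$, its composite with the quasi-isomorphism $\FF\to R$ is zero. This proves the claim.

Let $z\in Z$ be a closed point over $\gm$. The fiber $\cK|_z$ is the complex $\cdots\to A_2\to A_1\to k$. Its last differential is a surjection $\xi_z$, and the others are zero. Since $\varphi|_z$ is zero on homology, every product of $c$ elements of $\ker\xi_z\oplus A_{\geq2}$ vanishes.

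Now take $c$ elements of $A_+$, each of a single homological degree, and let $g_1,\dots,g_s\in I$ represent those lying in $A_1=I/\gm I$. If the corresponding sections of $\cO_Z(-D)$ have a common zero $z$ over $\gm$, then the product vanishes, by the last paragraph.

Otherwise they generate $\cO_Z(-D)$ near $\pi^{-1}(\gm)$, so $(g_1,\dots,g_s)$ is a reduction of $IS_\gm$. Then $s=c$, and the $g_i$ form a regular sequence generating an $I$-primary ideal of $S_\gm$. In the regular local ring $S_I$ they generate a parameter ideal of multiplicity 1, hence the maximal ideal. Thus they generate $IS_\gm$, and $I$ is a complete intersection, contrary to hypothesis.
\end{proof}

\section{\texorpdfstring{$\wedge^2V\to G$}{The map to G}}\label{sec:G}

We now begin the proof of Theorem~\ref{main}. Put
\[
q=g-1\geq 1,\qquad d=2g+2=2q+4\geq6 .
\]
Choose a graded complement $U$ to $B_+^2$ in $B_+$; it lies in degrees $1,\dots,q+1$. The algebra $B=k\oplus U\oplus B_+^2$ is determined by the surjection $\Sym^2U\to B_+^2$, where $\Sym$ is taken in the graded-commutative sense.

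The last $q+1$ terms of the Koszul complex on $x_1^2,\dots,x_d^2$ resolve a module that is locally free on $\PP$, of rank $\binom{d-1}q\geq5$. Twist it to be generated in degree 0, and let $E$ be the sum of $\dim_kB$ copies. Define $V$ by a general map
\[
0\longrightarrow S(-2)^{\rank E-4}\longrightarrow E\longrightarrow V\longrightarrow0 .
\]
By Bertini's theorem, $V$ is locally free of rank 4 outside a closed set $\Sigma\subset\PP$ of codimension $\geq5$. Along $\Sigma$ it has local projective dimension $\leq1$. Its minimal resolution $P$ has length $q$. For $0\leq i\leq q$, the module $P_i$ is generated in degree $2i$ and has rank $\geq\dim_kB$.

We may therefore choose a surjection from $\widetilde U:=T(V)[1]$ onto $U$ that preserves homological degree. Let
\[
\mu:\Sym^2\widetilde U\longrightarrow\Sym^2U\longrightarrow B_+^2
\]
be the composite. Set $M=\wedge^2V$.

\begin{lemma}\label{M}
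\begin{enumerate}
\item For every prime $\gp$ we have $\depth V_\gp\geq\min(4,\codim\gp)$ and $\depth M_\gp\geq\min(3,\codim\gp)$.
\item Exterior multiplication identifies $\Sym^2\widetilde U$ with $T(M)[2]$. In particular, $T_i(M)$ lies in internal degree $2i$ and vanishes for $i>2q$.
\item For some $e>0$, exterior multiplication gives a symmetric pairing $M\times M\to S(e)$ that identifies $M$ with $M^*(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $\wedge^2P=\Sym^2(P[1])[-2]$ is minimal, has length $2q=d-4$, and has $H_0=M$. Locally on $\PP\setminus\Sigma$ it is homotopy equivalent to a free module, and locally along $\Sigma$ to a free complex of length $\leq2$. Since $\codim\Sigma\geq5$, the acyclicity lemma shows that it resolves $M$. This gives (2), and (1) follows from the Auslander--Buchsbaum formula.

The reflexive hull of $\wedge^4V$ is $S(e)$, where $e=c_1(E)+2(\rank E-4)$. This is positive because $E$ is globally generated. The induced map $M\to M^*(e)$ is a map of reflexive modules and an isomorphism off $\Sigma$, which proves (3).
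\end{proof}

By Theorem~\ref{AB}, dualizing the start of a minimal resolution of $M^*\cong M(-e)$ gives an exact sequence
\begin{equation}\label{eq:C}
0\longrightarrow M\overset\iota\longrightarrow F^0\longrightarrow F^1\longrightarrow F^2\longrightarrow C\longrightarrow0 .
\end{equation}
The free module $F^0$ is generated in degree $-e<0$, so $\iota(M)\subset\gm F^0$ and $T(\iota)=0$. Hence $T_{i+3}(C)=T_i(M)$ for $i\geq0$, and $\pd C\leq 2q+3<d$. The map $\iota$ is injective on fibers over $\PP\setminus\Sigma$.

\begin{proposition}\label{G}
There is an integer $a_0\geq d$ such that, for every $a\gg0$, there are a finitely generated module $G$ and a map $\alpha_0:M\to G$ with the following properties.
\begin{enumerate}
\item $G$ has depth 3 and is locally free on $\PP$ of even rank $\rho\geq2$.
\item $T(G)$ lies in internal degrees between $-a$ and $a_0$.
\item $\pd G^*\leq2$, and $T(G^*)$ lies in internal degrees between $a-2$ and $a$.
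\item The kernel of $T(\alpha_0)$ is $\ker\mu$.
\item The elements of degree $3-a$ in $G$ generate the sheaf $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
The graded $k$-dual of the Koszul complex on the variables is a graded injective resolution of $k$. Let $\Omega^{-n}$ be its module of $n$-cocycles, so that $\Omega^0=k$. These modules have finite-dimensional graded pieces and vanish in high degrees. The terms of the resolution have $T_i=0$ for $i\neq d$. The connecting maps therefore give isomorphisms
\begin{equation}\label{eq:shift}
T_i(\Omega^{-n})\cong T_{i-n}(k)\qquad\text{for }i<d .
\end{equation}

Let $\lambda$ be a linear functional on $T_j(M)=T_{j+3}(C)$, with $0\leq j\leq2q$. It is an element of degree 0 in $\Ext_S^{j+3}(C,k(-2j))$, so it is represented by a map
\[
C\longrightarrow J_\lambda:=\Omega^{-j-3}(-2j).
\]
By \eqref{eq:shift}, this induces maps $T_i(M)\to T_{i-j}(k)(-2j)$ for $0\leq i\leq 2q$. For $i=j$ the map is $\pm\lambda$. For $i<j$ the target is zero. For $i>j$ the source and target lie in the distinct internal degrees $2i$ and $i+j$. So the only nonzero component is $\pm\lambda$.

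Choose a finite nonempty list of such functionals, zero being allowed, whose common kernel is $\ker\mu$. Let $J$ be the sum of two copies of each $J_\lambda$, with the resulting map $C\to J$. For $a\gg0$ the submodule $J_{\geq-a}$, which has finite length, is nonzero and contains the image of $C$. Let $G$ be its third syzygy, and let $\alpha_0:M\to G$ be obtained by lifting $C\to J_{\geq-a}$ along \eqref{eq:C}. Then (1) holds; the rank is even because each summand was taken twice.

Computing Tor with the Koszul complex shows that
\begin{equation}\label{eq:trunc}
T_i(J_{\geq-a})_n=\begin{cases}T_i(J)_n&\text{if }n>i-a,\\0&\text{if }n<i-a.\end{cases}
\end{equation}
Since $J$ vanishes in high degrees, this gives (2). Since $T(M)$ lies in nonnegative internal degrees, it also gives (4).

By \eqref{eq:shift} we have $T_i(J)=0$ for $i\leq2$. So the first three modules in the minimal resolution of $J_{\geq-a}$ are generated in degrees $-a$, $1-a$ and $2-a$. Their duals resolve $G^*$, because $\Ext^i_S(J_{\geq-a},S)=0$ for $i\leq3$. This gives (3).

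For (5) we may treat one summand $J_\lambda$ at a time. If $j>0$, then $T_3(J_\lambda)=0$, so $G$ is generated in degree $3-a$ by \eqref{eq:trunc}. If $j=0$, the inclusion into $\Omega^{-3}$ defines a class in $\Ext^3_S(J_{\geq-a},k)=\Hom_S(G,k)$. By \eqref{eq:shift} and \eqref{eq:trunc}, this map $G\to k$ is surjective on $T_0$ and $T_1$, and its kernel on $T_0$ lies in degree $3-a$. The long exact sequence shows that $\ker(G\to k)$ is generated in degree $3-a$. It defines the same sheaf as $G$.
\end{proof}

From now on we fix such an $a$ with $a>a_0+e+6$.

\section{\texorpdfstring{$\wedge^2N\to L$}{The map to L}}\label{sec:N}

Consider the affine space of pairs $(\alpha,\tau)$, where
\[
\alpha\in\alpha_0+\Hom_S(F^0,G)_0\circ\iota,\qquad\tau\in(\wedge^2G)_{-e}.
\]
Every such $\alpha$ has $T(\alpha)=T(\alpha_0)$, since $T(\iota)=0$. Using Lemma~\ref{M}(3), write $\alpha^*:G^*(e)\to M$ for the transpose of $\alpha$. Regard $\tau$ as a skew-symmetric map $G^*(e)\to G$, and set
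\[
\beta=\alpha\alpha^*+\tau:\ G^*(e)\longrightarrow G,\qquad f=\det\beta,\qquad L=\coker\beta .
\]
The transpose of $\beta$ satisfies $\beta+\beta^*=2\alpha\alpha^*$. Let $Q=S/(f)$ and $Y=\operatorname{Proj}Q$.

\begin{lemma}\label{general}
For general $(\alpha,\tau)$ we have $f\neq0$. There is a closed set $\Sigma'\supset Y\cap\Sigma$, of codimension $\geq6$ in $\PP$, such that the following hold at every closed point $x\in Y\setminus\Sigma'$.
\begin{enumerate}
\item $\alpha^*$ is injective on $\ker(\beta|_x)$, and $\alpha$ maps $M|_x$ onto $L|_x$.
\item Either $\beta|_x$ has corank 1 and $Y$ is smooth at $x$, or $\beta$ is locally the direct sum of an invertible matrix and a $2\times2$ matrix whose entries are part of a regular system of parameters of $\cO_{\PP,x}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{G}(5), the value of $\tau$ at any given point of $\PP$ can be any skew-symmetric matrix. Since $\rho$ is even, a general $\beta$ is invertible at that point. Applying this to one point on each component of $\Sigma$, we see that $Y\cap\Sigma$ has codimension $\geq6$.

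At a point $x\notin\Sigma$, the pair $(\alpha|_x,\tau|_x)$ can take any value, because $\iota|_x$ is injective. We work on fibers at $x$, where
\[
\ker\alpha^*\cap\ker\beta=\ker\alpha^*\cap\ker\tau=\ker\alpha^*\cap\ker\beta^* .
\]
Requiring a given line to lie in this space imposes $6+(\rho-1)$ independent linear conditions. The lines form a family of dimension $\rho-1$. So for general $(\alpha,\tau)$ the space is zero outside a set of codimension $\geq6$. Its vanishing is equivalent to (1).

Where (1) holds, we claim that the family of all the maps $\beta$ is transverse to the stratification of matrices by rank. The conormal space to the stratum through $\beta|_x$ is $\ker\beta\otimes\ker\beta^*$. Suppose that an element $\theta$ of this space annihilates all first-order variations of $\beta$. Varying $\tau$ shows that $\theta$ is a symmetric tensor. Varying $\alpha$ then shows that $(\alpha^*\otimes1)\theta=0$. By (1), $\theta=0$, as claimed.

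By generic smoothness, for general $(\alpha,\tau)$ the scheme where $\beta$ has corank exactly $r$ is smooth of codimension $r^2$ in the open subset of $\PP\setminus\Sigma$ where (1) holds. Adding the locus $r\geq3$ to $\Sigma'$ gives (2).
\end{proof}

Fix a general pair, and let $Y^\circ$ be the corank 1 locus in $Y\setminus\Sigma'$. By Proposition~\ref{G}(5) we have $c_1(G)\geq\rho(a-3)$, so
\begin{equation}\label{eq:deg}
\deg f=2c_1(G)-\rho e\geq\rho(2a-6-e)>2a .
\end{equation}
The complement of the smooth open set $Y^\circ$ has codimension $\geq3$ in $Y$, so $Q$ is a normal domain. The adjugate of $\beta$ shows that $fL=0$. In the exact sequence
\begin{equation}\label{eq:L}
0\longrightarrow G^*(e)\overset\beta\longrightarrow G\longrightarrow L\longrightarrow0
\end{equation}
we have $\depth G=3$ and $\depth G^*\geq d-2\geq4$. Hence $\depth L\geq3$. Away from $\gm$, the module $L$ is locally maximal Cohen--Macaulay over $Q$. In particular it is reflexive of rank 1.

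\begin{proposition}\label{N}
The degree of $f$ is $2h$ for an integer $h>a$, and there is an exact sequence
\begin{equation}\label{eq:N}
0\longrightarrow V(-h)\overset\sigma\longrightarrow V\longrightarrow N\longrightarrow0
\end{equation}
with the following properties.
\begin{enumerate}
\item $N$ is a reflexive $Q$-module of rank 2, locally free on $Y^\circ$.
\item The composite $\wedge^2V\overset\alpha\to G\to L$ factors through a map $\wedge^2N\to L$ that is an isomorphism on $Y^\circ$.
\item If $x\in Y\setminus\Sigma'$ is a point of corank 2, then $N_x\cong\cO_{Y,x}\oplus L_x$.
\end{enumerate}
\end{proposition}

\begin{proof}
On the generic fiber of $M$, a vector space over $k(\PP)$, consider the Cayley transform
\[
\gamma=1-2\alpha^*\beta^{-1}\alpha .
\]
Its adjoint for the pairing on $M$ is $\gamma^*=1-2\alpha^*(\beta^*)^{-1}\alpha$. Since $2\alpha\alpha^*=\beta+\beta^*$, we get
\begin{align*}
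\gamma^*\gamma&=1-2\alpha^*\big((\beta^*)^{-1}+\beta^{-1}-(\beta^*)^{-1}(\beta+\beta^*)\beta^{-1}\big)\alpha=1,\\
\det\gamma&=\det(1-2\beta^{-1}\alpha\alpha^*)=\det(-\beta^*)/\det\beta=(-1)^\rho=1 .
\end{align*}
By Lemma~\ref{spin}, $\gamma=u\,(\wedge^2\sigma)^{-1}$ for a rational endomorphism $\sigma$ of $V$ and a scalar $u$. Since $S$ is factorial, we may multiply $\sigma$ by a ratio of forms so that it is regular and nonzero at the generic point of every divisor. As $V$ is reflexive, $\sigma$ is then a map $V(-h)\to V$ for some $h$. Let $N$ be its cokernel.

We compute $\sigma$ along each prime divisor of $\PP$. Let $0\leq n_1\leq n_2\leq n_3$ be the valuations of its four elementary divisors there. Taking determinants shows that $u$ has valuation $(n_1+n_2+n_3)/2$. So the six elementary divisors of $\gamma$ have valuations
\[
\pm\tfrac12(n_2+n_3-n_1),\qquad\pm\tfrac12(n_1+n_3-n_2),\qquad\pm\tfrac12(n_1+n_2-n_3),
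\]
listed in weakly decreasing order of absolute value.

Along a divisor other than $Y$ the map $\gamma$ is regular. All six numbers then vanish, and $\sigma$ is invertible. Along $Y$ we have
\begin{equation}\label{eq:res}
f\gamma=f-2\alpha^*\adj(\beta)\,\alpha .
\end{equation}
At the generic point of $Y$, the adjugate induces an isomorphism from $\coker\beta$ to $\ker\beta$. By Lemma~\ref{general}(1), the reduction of $f\gamma$ modulo $f$ therefore has rank 1, and it has the same kernel as $M\otimes k(Y)\to L\otimes k(Y)$. Thus exactly one of the six numbers is negative, and it equals $-1$. It follows that $(n_1,n_2,n_3)=(0,1,1)$.

Consequently $u=f$ and $\det\sigma=f^2$ up to constants. This gives $\deg f=2h$, and $h>a$ by \eqref{eq:deg}. The map $\sigma'=f\sigma^{-1}$ is regular in codimension 1, hence regular, so $N$ is a $Q$-module of rank 2. Lemma~\ref{M}(1) gives $\depth N_\gp\geq\min(3,\dim Q_\gp)$, so $N$ is reflexive. On $Y^\circ$ it is locally maximal Cohen--Macaulay over a regular ring, hence locally free. This proves (1).

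At the generic point of $Y$, choose bases in which $\sigma=\operatorname{diag}(1,1,f,f)$, and let $v_1,\dots,v_4$ be the basis of the target. Then $v_3,v_4$ is a basis of $N$. Modulo $f$, the map $f\gamma$ is a unit multiple of $\wedge^2\sigma'$, so its kernel is spanned by the $v_i\wedge v_j$ other than $v_3\wedge v_4$. Hence $\wedge^2V\to\wedge^2N$ and $\wedge^2V\to L$ have the same kernel at that point. Since $L$ is torsion-free over $Q$, we obtain the factorization in (2). On $Y^\circ$ it is a surjection of line bundles by Lemma~\ref{general}(1), hence an isomorphism.

Finally, let $x$ be as in (3), with maximal ideal $\gm_x\subset\cO_{\PP,x}$. Then $f\in\gm_x^2$. The linear part of $\adj\beta$ is nonzero and factors through $\coker(\beta|_x)$ and $\ker(\beta|_x)$. By \eqref{eq:res} and Lemma~\ref{general}(1), the map $\wedge^2\sigma'$ is nonzero modulo $\gm_x^2$. So $\sigma'$ has a unit entry, and the matrix factorization $(\sigma,\sigma')$ of $f$ has a direct summand $(f,1)$. Thus $N_x=\cO_{Y,x}\oplus N'$, with $N'$ reflexive of rank 1. The map in (2) restricts to a map $N'\to L_x$ that is an isomorphism in codimension 1, and therefore an isomorphism.
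\end{proof}

\section{\texorpdfstring{$0\to L\to N\to Q\to R\to0$}{The variety}}\label{sec:X}

Choose $\delta>3dh$ so large that $\Hom_Q(N,Q)$ is generated in degrees $<\delta$. Let $s$ be a general element of $\Xi=\Hom_Q(N,Q)_\delta$, and put
\[
R=Q/s(N)=S/I,\qquad X=\operatorname{Proj}R .
\]
Clearly $I\subset\gm^2$.

\begin{proposition}\label{X}
The ideal $I$ is prime of codimension 3. The ring $R$ is resolved by a graded-commutative DG algebra
\[
\EE:\quad0\longrightarrow L(-2\delta)\longrightarrow N(-\delta)\overset s\longrightarrow Q ,
\]
whose product is the map $\wedge^2N\to L$. If $g=2$, then $X$ is smooth.
\end{proposition}

\begin{proof}
By Bertini's theorem, $X^\circ=X\cap Y^\circ$ is empty or smooth of codimension 2 in $Y^\circ$. So the complement of $Y^\circ\setminus X$ has codimension $\geq2$ in $Y$. On this open set, the Koszul map $v\wedge w\mapsto s(v)w-s(w)v$ identifies $L(-2\delta)$ with $\ker s$. Both modules are reflexive, so the identification extends, and $\EE$ is a resolution. The Leibniz rule holds generically, hence everywhere.

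At a prime of $Q$ of codimension $\geq3$, all three terms of $\EE$ have depth $\geq3$, so that prime is not associated to $R$. Thus $I$ is unmixed of codimension 3 in $S$. It follows that $X^\circ$ is dense in $X$ and that $R$ is reduced.

By the choice of $\delta$, vanishing at two distinct points of $Y^\circ$ imposes four independent conditions on $\Xi$. The set of triples $(x,x',s)$, with $x\neq x'$ in $Y^\circ$ and $s$ vanishing at both, is therefore a vector bundle over an irreducible variety. Over the generic point of $\Xi$ it is the complement of the diagonal in $X^\circ\times X^\circ$, which is dense because $\dim X>0$. So this product is irreducible, and the generic $X^\circ$ is geometrically irreducible. Hence $I$ is prime for general $s$.

Now let $g=2$, so that $\PP=\PP^5$ and $\Sigma'$ is empty. Then $\Gamma=Y\setminus Y^\circ$ is empty or a smooth curve, and it remains to check smoothness of $X$ along $\Gamma$. Near $x\in\Gamma$, the module $L$ is presented by a matrix $\left(\begin{smallmatrix}y_1&y_2\\y_3&y_4\end{smallmatrix}\right)$ of local equations of $\Gamma$. Its $\cO_{Y,x}$-dual is minimally generated by the two rows of the adjugate. Using Proposition~\ref{N}(3), write $s=(s_1,s_2)$, where
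\[
s_1\in\cO_{Y,x},\qquad s_2=p\,(y_4,-y_2)+p'(-y_3,y_1).
\]
We have $x\in X$ exactly when $s_1(x)=0$.

Suppose this holds, that $ds_1$ is nonzero on the tangent line to $\Gamma$, and that $p$ or $p'$ is a unit. Then $py_4-p'y_3$ and $p'y_1-py_2$ generate an ideal of $\cO_{\PP,x}$ containing $y_1y_4-y_2y_3$. Together with $s_1$ they define $X$, and the three differentials are independent. So $X$ is smooth at $x$.

The space $\Xi$ maps onto $\Hom(N_x,\cO_{Y,x})$ modulo $\gm_x^2$. The functionals $s$ for which $x$ is a point of $X$ not of this kind therefore lie in a subset of codimension $\geq2$ in $\Xi$. Since $\dim\Gamma\leq1$, a general $s$ has no such point.
\end{proof}

\medbreak
\noindent\textbf{Conclusion of the proof of Theorem~\ref{main}:} Let $K^S$ be the Koszul complex of $S$. The map $K^S\otimes_S\EE\to K^R$ is a quasi-isomorphism of DG algebras, and we use it to compute $A=T(R)$.

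The maps $T(\sigma)$ and $T(\beta)$ are zero, because their sources and targets lie in disjoint internal degrees: we have $h>2q$ and $a-2-e>a_0$. So \eqref{eq:N} and \eqref{eq:L} give
\[
T(N)=T(V)\oplus T(V(-h))[1],\qquad T(L)=T(G)\oplus T(G^*(e))[1].
\]
The homologies of the three complexes $K^S\otimes E_i$, for $E_i$ the terms of $\EE$, also lie in disjoint internal degrees. Hence $A_+$ is the direct sum of the following four spaces.
\[
\begin{array}{l|l}
\text{summand}&\text{internal degrees}\\\hline
T_1(Q)&2h\\
T(V(-\delta))[1]=\widetilde U(-\delta)&[\delta,\ \delta+2q]\\
T(V(-h-\delta))[2]&[\delta+h,\ \delta+h+2q]\\
T(L(-2\delta))[2]&[2\delta-a,\ 2\delta+a]
\end{array}
\]

Give $A_+$ the operations $m_r$ of Theorem~\ref{kad}. A value of $m_r$ has homological degree $\geq2r-2$, so $m_r=0$ for $r>d$. For $2\leq r\leq d$, take $r$ inputs from the rows of the table. Assign the four rows the weights $0,1,1,2$, let $w$ be the total weight of the inputs, and let $n$ be the sum of their internal degrees. Recall that $2q<a<h$ and $\delta>3dh$.
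\begin{itemize}
\item If $w=0$, then $2h<n<\delta$.
\item If $w=1$, then $\delta+2h\leq n<2\delta-a$.
\item If $w=2$, then $n>2\delta+a$, unless $r=2$ and both inputs come from the second row.
\item If $w\geq3$, then $n>2\delta+a$.
\end{itemize}
Outside the one exceptional case, $A$ is zero in internal degree $n$. Thus $m_r=0$ for $r\geq3$, so $K^R$ is formal. Moreover, the only nonzero products in $A_+$ are those between elements of $\widetilde U$.

An element of $\widetilde U$ is represented by a cycle $z_1+z_0$ with $z_i\in K^S\otimes E_i$. In the internal degrees of the last row, the projection $K^S\otimes\EE\to K^S\otimes E_2$ is a quasi-isomorphism. It sends a product $(z_1+z_0)(z_1'+z_0')$ to $z_1z_1'$. By Lemma~\ref{M}(2) and Proposition~\ref{N}(2), the multiplication on $\widetilde U$ is therefore the composite
\[
\Sym^2\widetilde U=T(\wedge^2V)[2]\xrightarrow{\ T(\alpha)\ }T(G)[2]\ \subset\ T(L)[2].
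\]
Its kernel is $\ker\mu$, by Proposition~\ref{G}(4). This identifies $A_+^2$ with $B_+^2$ and the multiplication with $\mu$.

Split the surjection $\widetilde U\to U$. Then $k\oplus U\oplus A_+^2$ is a subalgebra isomorphic to $B$. Let $W$ be the sum of the first and third rows of the table, the kernel of $\widetilde U\to U$, and a graded complement to $A_+^2$ in the last row. Then $WA_+=0$, so $A=B\ltimes W$. Together with Proposition~\ref{X}, this proves the theorem.\qed

\end{document}
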